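\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}{\noindent {\it Proof.}}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bn}{{\bf n}}

\begin{document}

\title{\bf Dispersionless coupled-mode equations and generic unbounded solutions
of the Gross--Pitaevskii equation with a periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long-time dynamics of the cubic Gross--Pitaevskii equation on $\R^2$ and $\R^3$
with a smooth, time-independent, periodic potential. For a residual set of potentials and every
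$s>1$, we prove that the solutions with an {\em unbounded} $H^s$ norm have a residual set of initial
data in $H^s$. This holds also for the defocusing equation and for arbitrarily small potentials and
data. Consequently, scattering and resolution into gap solitons and radiation fail generically in
$H^s$, and every gap soliton is unstable in this space. The proof uses Bloch modes whose dispersion
is made {\em flat} by Bragg resonances, after a small perturbation of an arbitrary finite-amplitude
potential. For wave packets of these modes we derive and justify {\em dispersionless coupled-mode
equations}. They reproduce in the whole space, at arbitrarily small mass, the resonant energy
cascade of the nonlinear Schr\"odinger equation on the torus.
\end{abstract}

\section{Introduction}

Light in a photonic lattice and a Bose--Einstein condensate in an optical lattice are both
described by the Gross--Pitaevskii equation
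\begin{equation}
\label{GP} i E_t = -\nabla^2 E + V(x) E + \sigma |E|^2 E, \qquad x \in \R^d, \quad \sigma = \pm 1 .
\end{equation}
Throughout this article $d \in \{2,3\}$, and $V$ belongs to the Fr\'echet space ${\cal V}$ of real
$C^\infty$ functions that are $2\pi$-periodic in each coordinate. In the defocusing case $\sigma=1$,
and for small $H^1$ data in the focusing case $\sigma=-1$, conservation of mass and energy makes
the solutions global and bounded in $H^1(\R^d)$. The basic question is how they behave as
$t \to \infty$.

If $V=0$ and $\sigma=1$, every solution in $H^s$, $s \geq 1$, scatters to a linear wave and stays
bounded in $H^s$ \cite{Dodson,GV}. A periodic potential adds localized standing waves, the {\em gap
solitons}, which exist in each finite gap of the spectrum of $-\nabla^2+V$ \cite{Pankov}. Dohnal,
Pelinovsky and Schneider \cite{DPS} described them by coupled-mode equations for two-dimensional
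separable potentials of finite amplitude, and justified these equations for time-dependent
solutions on long finite intervals. General potentials are treated in \cite{DU,DW,IW}, and further
finite-time approximation theorems are found in \cite{BSTU,DR,GMS}. It is natural to expect that,
on the infinite time interval, small solutions disperse and general solutions split into solitons and
radiation. In one dimension, small solutions do scatter if the cubic term is replaced by a power of
degree at least seven \cite{CV}. In higher dimensions the question has remained open.

A quite different behavior, the transfer of energy to ever shorter scales, is associated with {\em
confined} waves. Bourgain \cite{Bourgain} asked whether the defocusing cubic equation on the torus
$\mathbb{T}^2$ has solutions that are unbounded in $H^s$ for $s>1$. Colliander, Keel, Staffilani,
Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth, and recorded the further
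question whether unbounded growth is generic. Growth by any finite factor on $\mathbb{T}^2$ with a
smooth potential was proved by Bambusi, Guardia and Langella \cite{BGL}. Particular unbounded
solutions were constructed on $\R\times\mathbb{T}^2$ by Hani, Pausader, Tzvetkov and Visciglia
\cite{HPTV}, and recently on $\mathbb{T}^2$ by Chen \cite{Chen}. Genericity of unbounded solutions is
known for the integrable, nondispersive Szeg\H{o} equation \cite{GG}. The Schr\"odinger results just
quoted need two compact directions, in which the waves cannot separate. They give no information
on finite-mass solutions of (\ref{GP}), for which the linear operator has absolutely continuous
spectrum.

We show that the cascade takes place in the whole space nevertheless, and that it is the generic
behavior in the sense of Baire. Our main result, Theorem \ref{theorem-main} below, contains the
following statement.

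\begin{quote}
{\em There is a dense $G_\delta$ set ${\cal G} \subset {\cal V}$ such that, for every
$V \in {\cal G}$ and every $s>1$, the global solution of the defocusing equation (\ref{GP}) satisfies
\begin{equation}
\label{unbounded} \limsup_{t \to +\infty} \| E(\cdot,t) \|_{H^s(\R^d)} = \infty
\end{equation}
for all initial data in a dense $G_\delta$ subset of $H^s(\R^d)$. The same holds for the focusing
equation among the data that are small in $H^1(\R^d)$.}
\end{quote}

To our knowledge, not even one such solution was known for the defocusing cubic equation on $\R^d$
with a time-independent potential that is bounded with all its derivatives. The set ${\cal G}$
contains potentials arbitrarily close to zero, and potentials arbitrarily close to those of
\cite{DPS}.

Our strategy is suggested by a scaling argument. A wave packet of amplitude $\epsilon$ and width $L$
needs a time $\epsilon^{-2}$ to interact. At a nondegenerate band extremum it disperses in a time
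$L^2$, so interaction requires a mass $\epsilon^2L^d \gtrsim 1$. If instead the band is flat to fifth
order, the packet survives for a time $L^6$, and arbitrarily small mass suffices. To produce such a
band we couple a plane wave of large frequency $N$ to finitely many {\em satellites}, which are
plane waves of the same energy. The couplings must be smaller than a high power of $N^{-1}$,
because the perturbation has to be small in $C^\infty$. However, the given potential detunes the
waves by the much larger amount $N^{-2}$. We equalize these shifts by adding small harmonics whose
wave vectors are almost orthogonal to the individual plane waves. This is done at once for all
modes of a cascade. The satellites are put in general position, so that they create no new
four-wave interactions. Finally, since the potential is periodic, a small cascading packet can be
placed far away from any given initial datum.

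Several ingredients are borrowed. The finite-dimensional cascade is that of \cite{CKSTT}. Baire's
theorem was used to pass from instability to unbounded orbits by Hani \cite{Hani} and by G\'erard and
Grellier \cite{GG}. Multiple Bragg resonances are studied in \cite{AP}, and high-frequency eigenvalue
expansions in \cite{FKT}. Degenerate stationary points of dispersion relations are known in optics
as frozen modes \cite{FV}, and were engineered for time-periodic Dirac equations in \cite{BSS}.
The justification by an extended coupled-mode system and Gronwall's inequality is modeled on
\cite{BSTU,DPS}. The new step is the realization of a prescribed resonant system by flat modes near
an arbitrary potential.

Section \ref{S:modes} selects the resonant modes and their satellites. Section \ref{S:flat}
constructs the potential and the flat Bloch modes. The coupled-mode equations are analyzed in Section
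\ref{S:CME} and justified in Section \ref{S:time}. The main theorem is proved in Section
\ref{S:generic}. Section \ref{S:general} lists extensions and open problems.

\section{Resonant modes and their satellites}\label{S:modes}

Let $\Lambda \subset \Z^d$ be finite. A triple $\bn=(n_1,n_2,n_3) \in \Lambda^3$ is {\em resonant} if
$(n_1-n_2)\cdot(n_3-n_2)=0$. In this case we write $\bn \to n$, where $n=n_1-n_2+n_3$. The set
$\Lambda$ is {\em closed} if $n \in \Lambda$ for every resonant triple. Let $\Gamma(n)$ be the set of
triples $\bn \to n$ with $n_1 \neq n$ and $n_3 \neq n$. On a closed set, the resonant system of the
cubic equation on the torus reads
\begin{equation}
\label{resonant} i \dot r_n = \sigma \Big( -|r_n|^2 r_n + \sum_{\bn \in \Gamma(n)}
r_{n_1} \bar r_{n_2} r_{n_3} \Big), \qquad n \in \Lambda .
\end{equation}

\begin{proposition}[\cite{CKSTT}]
\label{prop-cascade} For every $s>1$ and $K>0$ there exist a finite closed set
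$\Lambda \subset \Z^2 \subset \Z^d$, a solution of (\ref{resonant}) and a time $T>0$ such that
$$
\sum_{n \in \Lambda} |n|^{2s} |r_n(T)|^2 > K \sum_{n \in \Lambda} |n|^{2s} |r_n(0)|^2 > 0 .
$$
\end{proposition}

This is the combination of Propositions 2.1 and 2.2 of \cite{CKSTT} that is made in Section 2 there.
Complex conjugation interchanges the two signs of $\sigma$.

We now attach satellites to each mode. A {\em configuration} consists of a vector $b \in \R^d$, the
{\em centers} $\xi_n=\xi_{n,0}=n+b \neq 0$ for $n \in \Lambda$, and {\em satellites}
$\xi_{n,1},\dots,\xi_{n,J} \in \R^d$ with $|\xi_{n,j}|=|\xi_n|$. Centers and satellites together are
called {\em carriers}. The configuration is {\em rational} if all carriers lie in $\mathbb{Q}^d$. A
{\em design} is a configuration together with nonzero real {\em detunings} $\beta_{n,j}$ and {\em
couplings} $w_{n,j}$, where $1 \leq j \leq J$. We put
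\begin{equation}
\label{Z-gamma} k_{n,j}=\xi_{n,j}-\xi_n, \qquad Z_n = 1+\sum_{j=1}^J \frac{w_{n,j}^2}{\beta_{n,j}^2},
\qquad \gamma_n=\sum_{j=1}^J \frac{w_{n,j}^4}{\beta_{n,j}^4}.
\end{equation}
Let ${\cal P}$ be the space of real polynomials of degree at most five in $p \in \R^d$. For
$\beta \neq 0$, let ${\cal J}(\beta,\xi) \in {\cal P}$ be the Taylor polynomial of
$(\beta+2\xi\cdot p)^{-1}$ at $p=0$.

\begin{definition}
\label{def-flat} A design is called flat if, for each $n \in \Lambda$, the polynomials
${\cal J}(\beta_{n,j},\xi_{n,j})$, $1 \leq j \leq J$, span ${\cal P}$ and
\begin{equation}
\label{flatness} 2\xi_n\cdot p - \sum_{j=1}^J \frac{w_{n,j}^2}{\beta_{n,j}+2\xi_{n,j}\cdot p}
= {\cal O}(|p|^6) \quad \mbox{as } p \to 0 .
\end{equation}
\end{definition}

\begin{lemma}
\label{lemma-design} There is a number $Z>1$ such that, for every $\Lambda$ and $\delta>0$, there
exists a flat design with $|b|<\delta$, $Z_n=Z$ and $\gamma_n<\delta$ for all $n$. Moreover, every
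configuration sufficiently close to that of a flat design belongs to a nearby flat design.
\end{lemma}

\begin{proof}
The polynomials ${\cal J}(\beta,v)$ with $\beta \neq 0$ and $|v|=1$ span ${\cal P}$. Indeed, if a
linear functional $l$ annihilates them, then
$\sum_{q=0}^5 (-2)^q \beta^{-q-1} l\big((v\cdot p)^q\big)=0$ for all $\beta \neq 0$. Hence $l$
annihilates all powers of linear forms up to degree five, and these span ${\cal P}$.

Expand the polynomial $2p_1$ in a basis of such polynomials, and write each coefficient as a
difference of two positive numbers. Since ${\cal J}(-\beta,-v)=-{\cal J}(\beta,v)$, we obtain
$$
2p_1=\sum_j z_j {\cal J}(\beta_j,v_j), \qquad z_j>0, \quad |v_j|=1,
$$
with a spanning family. Put $Z=1+\sum_j z_j/\beta_j^2$. Replacing each term by $M$ copies of weight
$z_j/M$ leaves $Z$ unchanged and divides $\sum_j z_j^2/\beta_j^4$ by $M$. We may therefore assume that
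the last sum is less than $\delta$. Take a small $b$ with all $\xi_n \neq 0$, and orthogonal
matrices $O_n$ with first column $\xi_n/|\xi_n|$. Then
$$
\xi_{n,j}=|\xi_n| O_n v_j, \qquad \beta_{n,j}=|\xi_n|\beta_j, \qquad w_{n,j}=|\xi_n|\sqrt{z_j}
$$
is the required design.

Condition (\ref{flatness}) is a linear system for the numbers $w_{n,j}^2$, with a surjective matrix
and a positive solution. It has a nearby positive solution after a small change of the
configuration. This gives the second assertion.
\end{proof}

For a triple $\bn \in \Lambda^3$ we write
$$
\xi_\bn=\xi_{n_1}-\xi_{n_2}+\xi_{n_3}, \qquad e_\bn=|\xi_{n_1}|^2-|\xi_{n_2}|^2+|\xi_{n_3}|^2 .
$$
Since $|\xi_\bn|^2-e_\bn=2(n_1-n_2)\cdot(n_3-n_2)$, the triple is resonant exactly when
$|\xi_\bn|^2=e_\bn$. For an integer array $m=(m_{n,j})_{n \in \Lambda,\,1 \leq j \leq J}$ we write
$m\cdot k=\sum m_{n,j}k_{n,j}$ and $|m|=\sum|m_{n,j}|$. From now on $\Lambda$ is closed.

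\begin{lemma}
\label{lemma-position} Let ${\cal C} \subset \Z^d\setminus\{0\}$ be finite and let $R \in \N$. The
rational configurations with the following properties are dense among all configurations.
\begin{itemize}
\item[{\rm (G1)}] No two carriers are parallel, and no carrier is orthogonal to a vector of
${\cal C}$.
\item[{\rm (G2)}] $m\cdot k \neq 0$ whenever $0<|m|\leq 4$.
\item[{\rm (G3)}] If $\bn \in \Lambda^3$, $|m| \leq R$ and $|\xi_\bn+m\cdot k|^2=e_\bn$, then
$\bn \to n$ for some $n \in \Lambda$, and $\xi_\bn+m\cdot k$ is one of the carriers
$\xi_{n,0},\dots,\xi_{n,J}$.
\end{itemize}
\end{lemma}

\begin{proof}
The centers satisfy (G1) when $b$ avoids the zeros of finitely many nontrivial polynomials. Fix such
a rational $b$ near the given one. The satellites then range over a product of spheres. This is a
connected real-analytic manifold. Its rational points are dense, because the reflections of $\xi_n$
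in rational hyperplanes are dense in the sphere of radius $|\xi_n|$. We can thus avoid the zeros of
any finite family of analytic functions that do not vanish identically. This gives (G1) and (G2).

For (G3), it remains to check the conclusion for those $(\bn,m)$ for which
$|\xi_\bn+m\cdot k|^2=e_\bn$ holds identically in the satellites. If $m=0$, the triple is resonant
and $\xi_\bn$ is a center, since $\Lambda$ is closed. Suppose that $m_{n,j} \neq 0$, and write
$\xi_\bn+m\cdot k=m_{n,j}\xi_{n,j}+\zeta$, where $\zeta$ does not depend on $\xi_{n,j}$. Comparing
the values at $\pm\xi_{n,j}$, we find $\xi_{n,j}\cdot\zeta\equiv0$, and hence $\zeta \equiv 0$.
Therefore all other entries of $m$ vanish, $\xi_\bn=m_{n,j}\xi_n$, and
$e_\bn=m_{n,j}^2|\xi_n|^2=|\xi_\bn|^2$. So $\bn$ is resonant and $\xi_\bn$ is a center parallel to
$\xi_n$. It follows that $\bn \to n$, $m_{n,j}=1$ and $\xi_\bn+m\cdot k=\xi_{n,j}$.
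\end{proof}

Let $V=\sum_c \hat V(c)e^{ic\cdot x}$ be a real trigonometric polynomial of mean zero. We shall see
that it shifts the energy of the plane wave $e^{iN\xi\cdot x}$ by $N^{-2}g(\xi;V)$ to leading order,
where
\begin{equation}
\label{shift} g(\xi;V)=\sum_{\hat V(c) \neq 0} \frac{|c|^2|\hat V(c)|^2}{4(\xi\cdot c)^2}.
\end{equation}
The poles of this function allow us to equalize the shifts at an arbitrarily small cost. We use the
index $\alpha=(n,j)$, $0 \leq j \leq J$, to label all carriers.

\begin{lemma}
\label{lemma-tuning} Let $V_0$ be a real trigonometric polynomial of mean zero, let $r,R \in \N$ and
$\delta>0$, and let a flat design be given. There exist nonzero vectors $c_\alpha \in \Z^d$, a
rational flat design within distance $\delta$ of the given one, a number $G$ and a real vector
$\eta^*=(\eta^*_\alpha)$ such that the family
$$
V_\eta(x)=V_0(x)+2\sum_\alpha \eta_\alpha \cos(c_\alpha\cdot x)
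$$
has the following properties.
\begin{itemize}
\item[{\rm (a)}] $\|V_{\eta^*}-V_0\|_{C^r}<\delta$.
\item[{\rm (b)}] {\rm (G1)--(G3)} hold with ${\cal C}=\{c \in \Z^d: 0<|c|\leq R\kappa\}$, where
$\kappa$ is the largest length of the $c_\alpha$ and of the frequencies of $V_0$.
\item[{\rm (c)}] $g(\xi_\alpha;V_{\eta^*})=G$ for all $\alpha$, and the map
$\eta \mapsto (g(\xi_\alpha;V_\eta))_\alpha$ has an invertible derivative at $\eta^*$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemmas \ref{lemma-design} and \ref{lemma-position}, we first pass to a nearby rational flat
design whose carriers $\xi_\alpha^0$ are pairwise nonparallel and are not orthogonal to any frequency
of $V_0$. For each $\alpha$ choose $c_\alpha \in \Z^d$ with
$$
\xi_\alpha^0\cdot c_\alpha=0, \qquad \xi_{\alpha'}^0\cdot c_\alpha \neq 0 \quad \mbox{for }
\alpha' \neq \alpha .
$$
The vectors $\pm c_\alpha$ are then distinct, and none is a frequency of $V_0$. This fixes $\kappa$.
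Put $G=1+\max_\alpha g(\xi_\alpha^0;V_0)$.

The same two lemmas give a sequence of rational flat designs that satisfy (b) and converge to the
design just chosen. For each of them,
$$
g(\xi_\alpha;V_\eta)=g(\xi_\alpha;V_0)+\sum_{\alpha'} B_{\alpha\alpha'} z_{\alpha'}, \qquad
B_{\alpha\alpha'}=\frac{(\xi_{\alpha'}\cdot c_{\alpha'})^2}{(\xi_\alpha\cdot c_{\alpha'})^2}, \qquad
z_\alpha=\frac{\eta_\alpha^2|c_\alpha|^2}{2(\xi_\alpha\cdot c_\alpha)^2}.
$$
Along the sequence, $B$ tends to the identity matrix. Hence the equations
$g(\xi_\alpha;V_\eta)=G$ have a solution with $z_\alpha \to G-g(\xi^0_\alpha;V_0) \geq 1$. The
amplitudes $\eta^*_\alpha=\sqrt{2z_\alpha}\,|\xi_\alpha\cdot c_\alpha|/|c_\alpha|$ are positive and
tend to zero. The derivative in (c) is $B\,{\rm diag}(2z_\alpha/\eta_\alpha^*)$. Any sufficiently
late term of the sequence has the required properties.
\end{proof}

\section{Bloch modes with flat dispersion}\label{S:flat}

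We fix the objects of Lemma \ref{lemma-tuning}, with $R \geq 3$, and an integer $\rho \geq 3$.
Constants may depend on all of them. In this section the couplings of the design are denoted by
$w^*$, while $w$ and $\eta$ vary near $w^*$ and $\eta^*$. Put
$$
W_w(\theta)=2\sum_{n \in \Lambda}\sum_{j=1}^J w_{n,j}\cos(k_{n,j}\cdot\theta).
$$
The potential will be $V_\eta(x)+aW_w(x/h)$, with $h=N^{-1}$ and $a=h^\rho$. We treat $\theta=x/h$ as
an independent variable and work with finite sums of the exponentials
$e^{i(\xi\cdot\theta+c\cdot x)}$. The norm $|\cdot|$ and the inner product
$\langle\cdot,\cdot\rangle$, which is linear in the second argument, are those that make these
exponentials orthonormal. With $D=-i\nabla$, we associate with each triple the operator
\begin{equation}
\label{operator} {\cal L}_\bn=|h^{-1}D_\theta+D_x+ahp|^2+V_\eta(x)+aW_w(\theta)-h^{-2}e_\bn-Gh^2 .
\end{equation}
The parameter $p \in \R^d$ is a rescaled quasi-momentum.

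The {\em depth} of an index $(\xi,c)$ relative to $\bn$ is the least integer $q \geq 0$ such that
$|c| \leq q\kappa$ and $\xi=\xi_\bn+m\cdot k$ for some $|m| \leq q$. Let $|F|_q$ be the norm of the
part of $F$ of depth at least $q$. Let ${\cal X}_\bn$ be the span of the exponentials of depth at
most $R$, and let ${\cal A}_\bn$ be the compression of ${\cal L}_\bn$ to ${\cal X}_\bn$. This is a
Hermitian matrix whose size does not depend on $h$. If $\bn \to n$, all these objects depend only on
$n$, and we write ${\cal L}_n$, ${\cal X}_n$, ${\cal A}_n$.

For $\bn \to n$, we call the indices $(\xi_{n,j},0)$, $0 \leq j \leq J$, {\em principal}. Their depth
is at most one. A nonresonant triple has no principal indices. We use the subscripts $P$ and $Q$ for
the blocks of principal and of nonprincipal indices.

\begin{lemma}
\label{lemma-Schur} Regard $(h,a,p,\eta,w)$ as independent variables near $(0,0,0,\eta^*,w^*)$. For
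every triple, the matrix ${\cal A}_{QQ}^{-1}$ extends analytically to $h=0$ and vanishes there. For
$n \in \Lambda$, the Schur complement of ${\cal A}_n$ is
\begin{equation}
\label{Schur} {\cal A}_{PP}-{\cal A}_{PQ}{\cal A}_{QQ}^{-1}{\cal A}_{QP}
={\rm diag}\big(\lambda_{n,j}(h,\eta)\big)+aM_n(p,w)+ah\,\widetilde M_n ,
\end{equation}
where $\widetilde M_n$ is analytic. The matrix $M_n$ has the diagonal entries $2\xi_{n,j}\cdot p$,
the entries $w_{n,j}$ in the positions $(0,j)$ and $(j,0)$, and zeros elsewhere. The functions
$\lambda_\alpha$ are real and analytic, and
\begin{equation}
\label{lambda} \lambda_\alpha(h,\eta)=h^2\big(g(\xi_\alpha;V_\eta)-G\big)+{\cal O}(h^3).
\end{equation}
\end{lemma}

\begin{proof}
The diagonal entry at $(\xi,c)$ is $h^{-2}(|\xi|^2-e_\bn)+2h^{-1}\xi\cdot c$ plus a polynomial in
$(h,a,p)$. The off-diagonal entries are polynomials in $(a,\eta,w)$. If $|\xi|^2=e_\bn$, then by (G3)
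we have $\bn \to n$ and $\xi=\xi_{n,j}$, and by (G1) we have $\xi\cdot c \neq 0$ unless $c=0$. Thus
every nonprincipal diagonal entry has a pole at $h=0$, with a constant leading coefficient. The
Neumann series gives the first assertion.

The Schur complement is therefore analytic. At $h=0$ it equals ${\cal A}_{PP}$, which is $aM_n$ by
(G2). At $a=0$ the matrix ${\cal A}_n$ does not couple different values of $\xi$, and does not depend
on $(p,w)$. So the Schur complement is then a diagonal matrix, which defines $\lambda_{n,j}(h,\eta)$.
The remainder vanishes both at $a=0$ and at $h=0$. This proves (\ref{Schur}).

To compute $\lambda_\alpha$, write $\xi=\xi_\alpha$, $V=V_\eta$ and
$d_c=2h^{-1}\xi\cdot c+|c|^2-Gh^2$. The Neumann series gives
$$
\lambda_\alpha=-Gh^2-\sum_c\frac{|\hat V(c)|^2}{d_c}
+\sum_{c,c'}\frac{\hat V(-c)\hat V(c-c')\hat V(c')}{d_c\,d_{c'}}+{\cal O}(h^3),
\qquad \frac1{d_c}=\frac{h}{2\xi\cdot c}-\frac{h^2|c|^2}{4(\xi\cdot c)^2}+{\cal O}(h^3).
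$$
In the first sum the terms of order $h$ cancel under $c \mapsto -c$, and the terms of order $h^2$
contribute $h^2g(\xi;V)$. The leading part of the second sum is
$$
-\frac{h^2}{4}\sum_{c_1+c_2+c_3=0}\frac{\hat V(c_1)\hat V(c_2)\hat V(c_3)}{x_1x_3},
\qquad x_l=\xi\cdot c_l \neq 0 .
$$
It vanishes after cyclic symmetrization, because
$\frac1{x_1x_3}+\frac1{x_1x_2}+\frac1{x_2x_3}=\frac{x_1+x_2+x_3}{x_1x_2x_3}=0$.
\end{proof}

The leading-order profiles of our modes are
\begin{equation}
\label{profile} \varphi_n(\theta)=e^{i\xi_n\cdot\theta}
-\sum_{j=1}^J\frac{w^*_{n,j}}{\beta_{n,j}}\,e^{i\xi_{n,j}\cdot\theta}, \qquad |\varphi_n|^2=Z_n .
\end{equation}
Our first theorem provides flat Bloch modes with these profiles, up to an error of high order in $h$,
together with a reduced resolvent.

\begin{theorem}
\label{theorem-flat} There exist $h_0,p_0,C>0$ and continuous functions $\eta(h)$, $w(h)$, with
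$\eta(0)=\eta^*$ and $w(0)=w^*$, such that the following holds for $0<h<h_0$, $|p|\leq p_0$,
$a=h^\rho$, $\eta=\eta(h)$ and $w=w(h)$.
\begin{itemize}
\item[{\rm (a)}] For each $n \in \Lambda$ there is $\psi_n(h,p) \in {\cal X}_n$, continuous up to
$h=0$, such that $\psi_n(0,0)=\varphi_n$, $1 \leq |\psi_n| \leq C$, and
\begin{equation}
\label{mode-bounds} |\psi_n|_q \leq Ch^{q-1} \quad (q \geq 1), \qquad
|{\cal L}_n\psi_n| \leq C\big(|p|^6+h^{R-1}\big).
\end{equation}
\item[{\rm (b)}] Let $\pi_\bn$ be the orthogonal projection onto $\psi_n$ if $\bn \to n$, and let
$\pi_\bn=0$ if $\bn$ is nonresonant. There is a linear map ${\cal R}_\bn(h,p)$ on ${\cal X}_\bn$,
continuous in $p$ and of norm at most $Ch^{-\rho}$, such that
\begin{equation}
\label{resolvent} |{\cal L}_\bn{\cal R}_\bn F-(F-\pi_\bn F)| \leq Ch^{R-1-\rho}\,[F], \qquad
[F]:=|F|+\sum_{q=3}^R h^{3-q}|F|_q .
\end{equation}
\end{itemize}
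\end{theorem}

\begin{proof}
Put $\beta_{n,0}=0$ and consider the equations $\lambda_\alpha(h,\eta)=h^\rho\beta_\alpha$. After
division by $h^2$ they read $g(\xi_\alpha;V_\eta)-G+{\cal O}(h)=0$. By Lemma \ref{lemma-tuning}(c)
and the Implicit Function Theorem, they have an analytic solution $\eta(h)$. With this choice and
$a=h^\rho$, the matrix (\ref{Schur}) equals $aS_n(h,p,w)$, where $S_n$ is analytic, Hermitian, and
$$
S_n(0,p,w)={\rm diag}(\beta_{n,j})+M_n(p,w).
$$
The block of $S_n$ with $j \geq 1$ is invertible for small $(h,p)$, since $\beta_{n,j} \neq 0$.
Eliminating it leaves a real analytic scalar function $f_n(h,p,w)$, and $f_n(0,p,w)$ is the left-hand
side of (\ref{flatness}). Consider the map that sends $(h,w)$ to the Taylor polynomials of degree five
in $p$ of all $f_n$. By Definition \ref{def-flat}, it vanishes at $(0,w^*)$ and its derivative in $w$
is onto ${\cal P}^\Lambda$ there. A second use of the Implicit Function Theorem gives $w(h)$ with
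$$
|f_n(h,p,w(h))| \leq C|p|^6, \qquad n \in \Lambda .
$$

Let $u_n=e^{i\xi_n\cdot\theta}$, and let ${\cal A}_n'$ be ${\cal A}_n$ with the row and column of
$u_n$ deleted. The two eliminations show that $\|({\cal A}_n')^{-1}\| \leq C/a$. They also give a
unique vector $\psi_n$ with
$$
\langle u_n,\psi_n\rangle=1, \qquad {\cal A}_n\psi_n=af_nu_n .
$$
Its principal part $\psi_P$ is determined by the rows $j \geq 1$ of $S_n$, and the rest is
$-{\cal A}_{QQ}^{-1}{\cal A}_{QP}\psi_P$. Hence $\psi_n$ is analytic in $(h,p)$, and
$\psi_n(0,0)=\varphi_n$.

Next we control the truncation at depth $R$. The off-diagonal part of ${\cal L}_\bn$ is bounded and
changes the depth by at most one. The diagonal entries of ${\cal A}_\bn$ of depth at least two are
nonprincipal, so they exceed $1/(Ch)$ in modulus. Consequently every $X \in {\cal X}_\bn$ satisfies
\begin{equation}
\label{depth} |X|_q \leq Ch\big(|{\cal A}_\bn X|_q+|X|_{q-1}\big) \quad (2 \leq q \leq R), \qquad
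|({\cal L}_\bn-{\cal A}_\bn)X| \leq C|X|_R .
\end{equation}
Taking $X=\psi_n$ and using induction on $q$, we obtain (\ref{mode-bounds}).

For (b), put $Y=F-\pi_\bn F$. If $\bn$ is nonresonant, let $X={\cal A}_\bn^{-1}Y$, which exists by
Lemma \ref{lemma-Schur}. If $\bn \to n$, use ${\cal A}_n'$ to find $X \perp u_n$ with
${\cal A}_nX-Y=zu_n$ for some scalar $z$. Pairing with $\psi_n$ gives
$z=\langle{\cal A}_n\psi_n,X\rangle-\langle\psi_n,Y\rangle=0$. In both cases ${\cal A}_\bn X=Y$ and
$|X| \leq Ch^{-\rho}|F|$, and we set ${\cal R}_\bn F=X$. By (\ref{mode-bounds}), we have
$|Y|_q \leq Ch^{q-3}[F]$ for $q \geq 2$. Induction in (\ref{depth}) gives
$|X|_q \leq Ch^{q-1-\rho}[F]$ for $1 \leq q \leq R$, and (\ref{resolvent}) follows.
\end{proof}

\begin{remark}
{\rm The true Bloch operator may have many other eigenvalues near those of our modes. We need no
information about them, because all time scales below are powers of $N$ that are fixed before $R$ is
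chosen.}
\end{remark}

\section{Dispersionless coupled-mode equations}\label{S:CME}

The coupled-mode equations of a flat design govern amplitudes $A_n(y,\tau)$, where $y \in \R^d$ and
$n \in \Lambda$:
\begin{equation}
\label{CME} iZ_n\partial_\tau A_n=\sigma\Big[2Z_n\Big(\sum_{n' \in \Lambda}Z_{n'}|A_{n'}|^2\Big)A_n
-(1+\gamma_n)|A_n|^2A_n+\sum_{\bn \in \Gamma(n)}A_{n_1}\bar A_{n_2}A_{n_3}\Big].
\end{equation}
They contain no derivatives in $y$, and they conserve $\sum_nZ_n|A_n|^2$ at each point. Thus data in
$C_c^\infty(\R^d)$ give global smooth solutions with a fixed compact support. We first identify the
nonlinearity with the projection of the cubic term onto the modes (\ref{profile}).

\begin{lemma}
\label{lemma-coefficients} If {\rm (G2)} holds, the square bracket in (\ref{CME}) equals
$$
\sum_{\bn \to n}C_\bn A_{n_1}\bar A_{n_2}A_{n_3}, \qquad
C_\bn=\langle\varphi_n,\varphi_{n_1}\bar\varphi_{n_2}\varphi_{n_3}\rangle .
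$$
\end{lemma}

\begin{proof}
The terms of $C_\bn$ correspond to the solutions of
$k_{n_1,j_1}+k_{n_3,j_3}=k_{n_2,j_2}+k_{n,j}$, where $k_{n,0}=0$. By (G2), the two sides must consist
of the same unordered pair of vectors, and the nonzero vectors $k_{n,j}$ are all distinct.

If $\bn \in \Gamma(n)$, the sets $\{n_1,n_3\}$ and $\{n_2,n\}$ are disjoint. All four vectors then
vanish, and $C_\bn=1$. If $\bn=(n',n',n)$ or $(n,n',n')$ with $n' \neq n$, the two indices belonging
to $n'$ agree, as do the two belonging to $n$. Hence $C_\bn=Z_nZ_{n'}$. If $\bn=(n,n,n)$, each of the
two pairings contributes $Z_n^2$, and the terms with four equal indices are counted twice. Hence
$C_\bn=2Z_n^2-(1+\gamma_n)$.
\end{proof}

The quantity that will measure the squared $H^s$ norm of a wave packet is
$$
Q_s(\tau)=\sum_{n \in \Lambda}Z_n|\xi_n|^{2s}\|A_n(\cdot,\tau)\|^2_{L^2(\R^d)} .
$$

\begin{lemma}
\label{lemma-growth} Let $s_0>1$ and $K>0$. There exist a closed set $\Lambda$, a flat design, a
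time $T_0>0$, data $A(\cdot,0) \in C_c^\infty$, and a compact interval $I \subset (1,\infty)$ with
$s_0$ in its interior, such that the solution of (\ref{CME}) satisfies
$$
Q_s(T_0)>K\,Q_s(0)>0
$$
for all $s \in I$, and for all designs sufficiently close to this one.
\end{lemma}

\begin{proof}
Take $\Lambda$, $r_n$ and $T$ from Proposition \ref{prop-cascade}, for the exponent $s_0$ and the
factor $2^dK$. Let $Z$ be as in Lemma \ref{lemma-design}, and put $T_0=ZT$. Choose
$\zeta \in C_c^\infty$ with $0 \leq \zeta \leq 1$, $\zeta=1$ for $|y| \leq 1$ and $\zeta=0$ for
$|y| \geq 2$. Put $A_n(y,0)=\zeta(y)r_n(0)$.

Consider first the limiting values $b=0$, $Z_n=Z$, $\gamma_n=0$. For $|y| \leq 1$ the solution is
$$
A_n(y,\tau)=\exp\Big(-2i\sigma Z\tau\sum_{n'}|r_{n'}(0)|^2\Big)\,r_n(\tau/Z).
$$
Since the volumes of the two balls have the ratio $2^d$, we get $Q_{s_0}(T_0)>KQ_{s_0}(0)>0$. Both
sides depend continuously on $(s,b,Z_n,\gamma_n)$, so the inequalities persist near the limiting
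values. Lemma \ref{lemma-design} provides a flat design in this neighborhood.
\end{proof}

\section{Justification of the coupled-mode equations}\label{S:time}

We now show that (\ref{CME}) describes solutions of (\ref{GP}) whose $L^2$ norm is as small as any
prescribed power of the wavelength.

\begin{theorem}
\label{theorem-approx} Let $V_0 \in {\cal V}$, $r,S \in \N$ and $\delta>0$, and let a flat design on
a closed set $\Lambda$ be given. Put
\begin{equation}
\label{exponents} \rho=r+3, \qquad \ell=2S+6\rho+8 .
\end{equation}
There exist a flat design with distinct carriers within distance $\delta$ of the given one, a
constant $C_0$, and a sequence of integers $N \to \infty$ with potentials $V_N \in {\cal V}$ and real
numbers $\omega_n=\omega_n(N)$, such that $\|V_N-V_0\|_{C^r}<\delta$ and the following holds.

Let $A \in C([0,T_0],H^6(\R^d))$ solve (\ref{CME}) for this design. For $\mu \in [N^{-S},1]$ put
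$L=N^\ell$, $\epsilon=\mu L^{-d/2}$ and
$$
E_{\rm app}(x,t)=\epsilon\sum_{n \in \Lambda}A_n(x/L,\epsilon^2t)\,\varphi_n(Nx)\,e^{-i\omega_nt}.
$$
Then, for all large $N$, equation (\ref{GP}) with $V=V_N$ has a solution
$E \in C([0,T_0/\epsilon^2],H^2(\R^d))$ such that the Fourier transform of $E(\cdot,0)$ is supported
in the ball of radius $C_0N$, and
\begin{equation}
\label{approximation} \sup_{0 \leq t \leq T_0/\epsilon^2}
\mu^{-1}\|E(\cdot,t)-E_{\rm app}(\cdot,t)\|_{L^2(\R^d)} \to 0 \quad \mbox{as } N \to \infty,
\end{equation}
uniformly in $\mu$.
\end{theorem}

\begin{proof}
{\it Step 1. The potential.} Trigonometric polynomials are dense in ${\cal V}$, and a constant in
the potential can be absorbed in the $\omega_n$. We may thus assume that $V_0$ is a trigonometric
polynomial of mean zero. Apply Lemma \ref{lemma-tuning} and Theorem \ref{theorem-flat} with
$R=6\ell$. Let $N=1/h$ run over the large multiples of a common denominator of the carriers, and put
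$$
V_N(x)=V_{\eta(h)}(x)+N^{-\rho}W_{w(h)}(Nx), \qquad
\omega_n=N^2|\xi_n|^2+Gh^2, \qquad \omega_\bn=N^2e_\bn+Gh^2 .
$$
Then $V_N \in {\cal V}$. Since $\rho>r$, we have $V_N \to V_{\eta^*}$ in $C^r$, so
$\|V_N-V_0\|_{C^r}<\delta$ for large $N$. Also $\omega_\bn=\omega_{n_1}-\omega_{n_2}+\omega_{n_3}$,
and $\omega_\bn=\omega_n$ if $\bn \to n$. All constants below are independent of $N$ and $\mu$.

For a finite sum $\Phi=\sum\Phi_{\xi,c}(y)e^{i(\xi\cdot\theta+c\cdot x)}$, let
$$
\Phi^\sharp(x)=\sum\Phi_{\xi,c}(x/L)\,e^{i(N\xi+c)\cdot x}.
$$
This operation respects products and complex conjugation. Only a fixed finite set of indices will
occur, so that
\begin{equation}
\label{sharp} \|\Phi^\sharp\|_{L^2} \leq CL^{d/2}\|\Phi\|_{L^2_y}, \qquad
\|\Phi^\sharp\|_{L^\infty} \leq C\|\Phi\|_{H^6_y}.
\end{equation}
Put $\nu=N^{\rho+1}/L$, so that $\nu \to 0$ and $ah\nu=1/L$. We regard every function of $p$ as a
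Fourier multiplier in $y$, by substituting $p=\nu D_y$. Then (\ref{operator}) gives the identity
\begin{equation}
\label{intertwine} (-\nabla^2+V_N-\omega_\bn)\Phi^\sharp=({\cal L}_\bn\Phi)^\sharp .
\end{equation}
Let $\Pi$ be the multiplier given by the characteristic function of $\{|p| \leq p_0\}$.

\smallskip
{\it Step 2. The extended coupled-mode system.} For $B=(B_n)_{n \in \Lambda}$ in $H^6$, define
$$
\Phi_n=\psi_n\Pi B_n, \qquad F_\bn=\Phi_{n_1}\bar\Phi_{n_2}\Phi_{n_3},
$$
and let $\widetilde F_\bn$ be the part of $\Pi F_\bn$ of depth at most $R$. Consider the system
\begin{equation}
\label{extended} i\partial_\tau B_n=\sigma\sum_{\bn \to n}
|\psi_n|^{-2}\langle\psi_n,\widetilde F_\bn\rangle, \qquad B(\cdot,0)=A(\cdot,0),
\end{equation}
where $|\psi_n|^{-2}\langle\psi_n,\cdot\rangle$ acts as a multiplier. This system does not involve
$\mu$.

The multipliers are uniformly bounded and $H^6$ is an algebra. So the right-hand side of
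(\ref{extended}) is Lipschitz on bounded sets of $H^6$, uniformly in $N$. As $N \to \infty$, the
symbols converge at each fixed frequency to their values at $h=0$, $p=0$, and hence the multipliers
converge strongly. By Lemma \ref{lemma-coefficients}, the vector field of (\ref{extended}) converges
at each point of $H^6$ to that of (\ref{CME}). The convergence is uniform on the compact set
$A([0,T_0])$. By Gronwall's inequality, $B$ exists on $[0,T_0]$ for large $N$, is bounded in
$C^1([0,T_0],H^6)$, and satisfies
\begin{equation}
\label{convergence} B_n \to A_n, \quad \Phi_n \to A_n\varphi_n \quad \mbox{in } C([0,T_0],H^6).
\end{equation}

The depth of a product of three exponentials, relative to $\bn$, is at most the sum of the depths
of the factors, relative to $n_1$, $n_2$, $n_3$. By (\ref{mode-bounds}), the part of $F_\bn$ of depth
at least $q$ is therefore ${\cal O}(h^{q-3})$ in $H^6$. It follows that $[\widetilde F_\bn]$, taken at
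each frequency, is bounded in $L^2$, and that
\begin{equation}
\label{truncation} \|F_\bn-\widetilde F_\bn\|_{L^2_y} \leq C(\nu^6+h^{R-2}).
\end{equation}

\smallskip
{\it Step 3. The residual.} Put $X_\bn=-{\cal R}_\bn\widetilde F_\bn$. Both $X_\bn$ and
$\partial_\tau X_\bn$ are ${\cal O}(N^\rho)$ in $H^6$. With $\tau=\epsilon^2t$, define
$$
U=U_1+\sigma\epsilon^3\sum_{\bn \in \Lambda^3}e^{-i\omega_\bn t}X_\bn^\sharp, \qquad
U_1=\epsilon\sum_{n \in \Lambda}e^{-i\omega_nt}\Phi_n^\sharp .
$$
Since $\epsilon^2N^\rho \leq N^{\rho-2\ell} \to 0$, the bounds (\ref{sharp}) and (\ref{convergence})
give, uniformly in $t$ and $\mu$,
\begin{equation}
\label{U-bounds} \|U\|_{L^\infty}+\|U_1\|_{L^\infty} \leq C\epsilon, \qquad
\|U-E_{\rm app}\|_{L^2}=o(\mu).
\end{equation}
Let ${\rm Res}=-iU_t-\nabla^2U+V_NU+\sigma|U|^2U$. System (\ref{extended}) implies
$i\partial_\tau\Phi_n=\sigma\sum_{\bn \to n}\pi_\bn\widetilde F_\bn$. Together with
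(\ref{intertwine}), this yields
\begin{align*}
{\rm Res}={}&\epsilon\sum_ne^{-i\omega_nt}({\cal L}_n\Phi_n)^\sharp
+\sigma\epsilon^3\sum_\bn e^{-i\omega_\bn t}\Big[(F_\bn-\widetilde F_\bn)
+(\widetilde F_\bn-\pi_\bn\widetilde F_\bn-{\cal L}_\bn{\cal R}_\bn\widetilde F_\bn)\Big]^\sharp\\
&-i\sigma\epsilon^5\sum_\bn e^{-i\omega_\bn t}(\partial_\tau X_\bn)^\sharp
+\sigma\big(|U|^2U-|U_1|^2U_1\big).
\end{align*}
We estimate the first line by (\ref{mode-bounds}), (\ref{truncation}) and (\ref{resolvent}), and the
second by the bounds on $X_\bn$ and (\ref{U-bounds}). The result is
$$
\|{\rm Res}\|_{L^2} \leq C\epsilon^3\Big[L^{d/2}\epsilon^{-2}\big(\nu^6+N^{\rho+1-R}\big)
+L^{d/2}\epsilon^2N^\rho\Big].
$$
Here $L^{d/2}\epsilon^{-2} \leq N^{2S}L^{9/2}$ and $L^{d/2}\epsilon^2 \leq L^{-1}$. The three terms
in the bracket are thus at most
$$
N^{2S+6\rho+6-3\ell/2}, \qquad N^{2S+\rho+1-3\ell/2}, \qquad N^{\rho-\ell}.
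$$
By (\ref{exponents}), each is at most $N^{-2}$. Hence
\begin{equation}
\label{residual} \|{\rm Res}\|_{L^2} \leq C\epsilon^3N^{-2}, \qquad 0 \leq t \leq T_0/\epsilon^2 .
\end{equation}

\smallskip
{\it Step 4. The error.} Let $E$ be the local $H^2$ solution with $E(\cdot,0)=U(\cdot,0)$, and put
$v=E-U$. We use the norm $\|v\|_N=\|v\|_{L^2}+N^{-2}\|\nabla^2v\|_{L^2}$. Since the $V_N$ are
uniformly bounded, this norm is uniformly equivalent to
$\|v\|_{L^2}+N^{-2}\|(-\nabla^2+V_N)v\|_{L^2}$, which the linear flow conserves. Rescaling the algebra
inequality for $H^2$ gives $\|v_1v_2\|_N \leq CN^{d/2}\|v_1\|_N\|v_2\|_N$.

Because of the cutoff $\Pi$, the Fourier transforms of $U$ and ${\rm Res}$ are supported in a ball of
radius $C_0N$. Thus (\ref{residual}) holds also in the norm $\|\cdot\|_N$, and Bernstein's inequality
gives $\|\nabla^jU\|_{L^\infty} \leq C\epsilon N^j$ for all derivatives of order $j \leq 2$. Duhamel's
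formula now yields
$$
\|v(t)\|_N \leq C\int_0^t\Big[\big(\epsilon+N^{d/2}\|v(t')\|_N\big)^2\|v(t')\|_N
+\epsilon^3N^{-2}\Big]dt' .
$$
As long as $N^{d/2}\|v\|_N \leq \epsilon$ and $t \leq T_0/\epsilon^2$, Gronwall's inequality gives
$\|v\|_N \leq C\epsilon N^{-2}$. Since $d \leq 3$, this improves the assumed bound for large $N$.
Therefore $E$ exists on $[0,T_0/\epsilon^2]$, and $\|v\|_{L^2} \leq C\epsilon N^{-2}=o(\mu)$ there.
With (\ref{U-bounds}), this proves (\ref{approximation}).
\end{proof}

\begin{corollary}
\label{cor-growth} Let $s_0>1$ and $K \geq 1$. There is a compact interval $I \subset (1,\infty)$,
with $s_0$ in its interior, such that the potentials with the following property are dense in
${\cal V}$. For every $s \in I$, equation (\ref{GP}) has a solution with
$E(\cdot,0) \in H^\infty=\bigcap_qH^q$ and
$$
\|E(\cdot,0)\|_{H^s}<1/K, \qquad \|E(\cdot,t)\|_{H^s}>K \quad \mbox{for some } t>0 .
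$$
\end{corollary}

\begin{proof}
Apply Lemma \ref{lemma-growth} with the factor $16K^4$. Given $V_0$, $r$ and a sufficiently small
$\delta$, apply Theorem \ref{theorem-approx} with an integer $S>\max I$. We may assume that
$C_0 \geq \max_n|\xi_n|$.

The functions $\chi_s(\xi)=\min(|\xi|,C_0)^s$ are bounded and Lipschitz, uniformly for $s \in I$. So
$\chi_s(D/N)$ acts on $\epsilon A_n(x/L,\tau)e^{iN\xi_{n,j}\cdot x}$ as multiplication by
$|\xi_n|^s$, up to an error $o(\mu)$ in $L^2$. Packets with distinct carriers are asymptotically
orthogonal, by the Riemann--Lebesgue Lemma. Hence (\ref{approximation}) gives
$$
\mu^{-1}\|\chi_s(D/N)E(\cdot,\tau/\epsilon^2)\|_{L^2} \to Q_s(\tau)^{1/2}, \qquad \tau \in \{0,T_0\},
$$
uniformly in $\mu$ and $s \in I$. For every function $f$ we have
$\|f\|_{H^s} \geq N^s\|\chi_s(D/N)f\|_{L^2}$. At $t=0$, the condition on the Fourier support also gives
$\|E\|_{H^s} \leq N^s\big(\|\chi_s(D/N)E\|_{L^2}+o(\mu)\big)$.

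Choose $\mu=N^{-s}/(2KQ_s(0)^{1/2})$, which lies in $[N^{-S},1]$ for large $N$. Then, uniformly for
$s \in I$,
$$
\|E(\cdot,0)\|_{H^s} \leq \frac1{2K}+o(1), \qquad \|E(\cdot,T_0/\epsilon^2)\|_{H^s} \geq 2K-o(1).
$$
Thus $V_N$ has the required property for large $N$.
\end{proof}

\section{Genericity of unbounded solutions}\label{S:generic}

We use the standard Cauchy theory for (\ref{GP}), see \cite{Cazenave}. Each $f \in H^1$ has a maximal
solution $E \in C([0,T_{\max}),H^1)$. It is unique among the weak solutions in
$L^\infty_{\rm loc}H^1$, it conserves mass and energy, and its $H^1$ norm tends to infinity if
$T_{\max}<\infty$. If $f \in H^s$ with $s>1$, then $E \in C([0,T_{\max}),H^s)$. Let
$$
{\cal B}(V,s,K)=\Big\{f \in H^s : \ \sup_{0 \leq t<T_{\max}}\|E(\cdot,t)\|_{H^s} \leq K\Big\}.
$$
Data in this set have $T_{\max}=\infty$. The set is invariant under translations by $2\pi\Z^d$.

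\begin{lemma}
\label{lemma-closed} Let $V_j$ be uniformly bounded smooth periodic potentials that converge locally
uniformly to a smooth periodic potential $V$. Let $s_j \to s>1$ and $f_j \in {\cal B}(V_j,s_j,K)$.
If $f_j \to f$ weakly in $H^1$, then $f \in {\cal B}(V,s,K)$.
\end{lemma}

\begin{proof}
The solutions $E_j$ are bounded in $L^\infty([0,\infty),H^1)$. By the equation, their time
derivatives are bounded in $L^\infty([0,\infty),H^{-1})$. By the Arzel\`a--Ascoli Theorem, along a
subsequence $E_j(t) \to E(t)$ weakly in $H^1$ for every $t \geq 0$. By Rellich's Theorem the
convergence is strong in $L^3_{\rm loc}$. So $E$ is a weak solution with potential $V$ and datum $f$,
and by uniqueness it is the maximal solution.

The Fourier transforms of $E_j(t)$ converge weakly in $L^2$, and the weights $(1+|\xi|^2)^{s_j}$
converge uniformly on balls. Hence the integral of $(1+|\xi|^2)^s|\hat E(\xi,t)|^2$ over any ball is
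at most $K^2$.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{theorem-main} Let $d \in \{2,3\}$. There is a dense $G_\delta$ set ${\cal G} \subset {\cal V}$
such that the following holds for every $V \in {\cal G}$, every $s>1$ and both signs of $\sigma$.
\begin{itemize}
\item[{\rm (i)}] For every $K \in \N$ there is a datum $f \in H^\infty$ with $\|f\|_{H^s}<1/K$ whose
solution satisfies $\|E(\cdot,t)\|_{H^s}>K$ at some time $t>0$.
\item[{\rm (ii)}] The data for which $\sup_{0 \leq t<T_{\max}}\|E(\cdot,t)\|_{H^s}=\infty$ form a
dense $G_\delta$ subset of $H^s(\R^d)$.
\item[{\rm (iii)}] If $\sigma=1$, or if $\sigma=-1$ and $\|f\|_{H^1}$ is sufficiently small, the
solutions in {\rm (ii)} are global, are bounded in $H^1$, and satisfy (\ref{unbounded}).
\end{itemize}
\end{theorem}

\begin{proof}
Fix $\sigma$. For $K \in \N$ and a compact interval $I \subset (1,\infty)$, let ${\cal F}(K,I)$ be the
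set of $V \in {\cal V}$ for which there exists $s \in I$ with
$$
\{f \in H^\infty : \ \|f\|_{H^s}<1/K\} \subset {\cal B}(V,s,K).
$$
This set is closed. Indeed, let $V_j \to V$ with $V_j \in {\cal F}(K,I)$, and pass to a subsequence
along which the exponents $s_j$ converge to some $s \in I$. If $f \in H^\infty$ and
$\|f\|_{H^s}<1/K$, then $\|f\|_{H^{s_j}}<1/K$ for large $j$. Lemma \ref{lemma-closed} with $f_j=f$
gives $f \in {\cal B}(V,s,K)$.

By Corollary \ref{cor-growth}, every $s_0>1$ lies in the interior of an interval $I$ for which
${\cal F}(K,I)$ is nowhere dense. For each $K$ and $\sigma$, select countably many of these intervals
that cover $(1,\infty)$. Let ${\cal G}$ be the complement of the union of all the selected sets
${\cal F}(K,I)$. By Baire's Theorem ${\cal G}$ is a dense $G_\delta$, and (i) holds on ${\cal G}$ by
construction.

Now fix $V \in {\cal G}$ and $s>1$. Each set ${\cal B}_K={\cal B}(V,s,K)$ is closed in $H^s$ by Lemma
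\ref{lemma-closed}. Suppose that it contains a ball with center $f$ and radius $\delta$. By (i), there
is $f_0 \notin {\cal B}_K$ with $\|f_0\|_{H^s}<\delta$. Take $x_j \in 2\pi\Z^d$ with
$|x_j| \to \infty$. Then $f+f_0(\cdot-x_j) \in {\cal B}_K$, and by translation invariance
$$
f(\cdot+x_j)+f_0 \in {\cal B}_K .
$$
These functions converge weakly to $f_0$. Lemma \ref{lemma-closed} gives $f_0 \in {\cal B}_K$, a
contradiction. So every ${\cal B}_K$ is nowhere dense, and (ii) follows from Baire's Theorem in $H^s$.

Under the assumptions of (iii), the conservation laws bound the $H^1$ norm, with the help of
Sobolev's inequality and a continuity argument if $\sigma=-1$. Hence $T_{\max}=\infty$. The $H^s$
norm is continuous in time, so it can be unbounded only as $t \to +\infty$.
\end{proof}

\begin{corollary}
\label{cor-scattering} Let $V \in {\cal G}$ and $s>1$.
\begin{itemize}
\item[{\rm (a)}] Consider the data whose solution is global and is asymptotic in $H^s$, as
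$t \to +\infty$, to the sum of a linear wave $e^{it(\nabla^2-V)}f_+$, with $f_+ \in H^s$, and finitely
many (possibly no) translated and phase-shifted gap solitons. These data form a meagre subset of
$H^s$. In particular, small-data scattering in $H^s$ fails.
\item[{\rm (b)}] The zero solution and every gap soliton are orbitally unstable in $H^s$. Each of
their neighborhoods contains data whose solution is unbounded in $H^s$.
\end{itemize}
\end{corollary}

\begin{proof}
For a large constant $c$, the norm $\|(c-\nabla^2+V)^{s/2}f\|_{L^2}$ is equivalent to $\|f\|_{H^s}$,
so linear waves are bounded in $H^s$. Gap solitons belong to $H^s$ by elliptic regularity. Thus the
solutions in (a) are bounded in $H^s$, and both assertions follow from Theorem
\ref{theorem-main}(ii).
\end{proof}

\begin{example}
{\rm The model potential of \cite{DPS} is $\eta\,(2-\cos x_1-\cos x_2)$. Its first gap is found there
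to open at $\eta \approx 0.1745$. An open gap survives small perturbations of the potential, and it
contains gap solitons by \cite{Pankov}. Hence arbitrarily $C^\infty$-small perturbations of this
potential, taken in ${\cal G}$, have gap solitons, and Corollary \ref{cor-scattering} applies to all
of them.}
\end{example}

\section{Extensions and open problems}\label{S:general}

We conclude with two variants that follow from the same proof, and with the questions that it leaves
open.

{\em Even potentials.} All harmonics added to $V_0$ are cosines. Theorem \ref{theorem-main} therefore
holds also within the class of potentials with $V(-x)=V(x)$.

{\em Other lattices.} Consider potentials $V(Mx)$ with $V \in {\cal V}$ and $M \in GL_d(\R)$. If $M$
is rational, the dual lattice $M^T\Z^d$ contains a multiple of every rational vector. The proof
applies without other changes if the frequencies $c$ are taken in this lattice and $N$ is
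sufficiently divisible. By Lemma \ref{lemma-closed}, the sets ${\cal F}(K,I)$ are closed as sets of
pairs $(M,V)$, and they are nowhere dense because rational matrices are dense. By the
Kuratowski--Ulam Theorem, Theorem \ref{theorem-main} holds for a residual set of lattices, as well as
for all rational ones.

{\em Prescribed potentials.} The set ${\cal G}$ is large in the sense of category, and we make no
claim about its measure. The proof does not decide whether a given potential, such as a separable
one, admits unbounded solutions. Real-analytic potentials would require Bloch modes with
exponentially small errors.

{\em Smoother data and rates of growth.} The data in Theorem \ref{theorem-main}(i) are smooth, but
the unbounded solutions are only known to lie in $H^s$, and we obtain no rate of growth. Our results
are compatible with scattering in the weaker norm $H^1$, and with scattering for small, smooth and
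well-localized data. We do not settle either question.

\begin{thebibliography}{99}

\bibitem{AP} D. Agueev and D. Pelinovsky, ``Modeling of wave resonances in low-contrast photonic
crystals'', SIAM J. Appl. Math. {\bf 65}, 1101--1129 (2005)

\bibitem{BGL} D. Bambusi, M. Guardia, and B. Langella, ``Growth of Sobolev norm for NLS with a
multiplicative potential'', arXiv:2612.26677 (2026)

\bibitem{BSS} A. Bloch, A. Sagiv, and S. Steinerberger, ``Slow dispersion in Floquet--Dirac
Hamiltonians'', arXiv:2603.28715 (2026)

\bibitem{Bourgain} J. Bourgain, ``Problems in Hamiltonian PDE's'', Geom. Funct. Anal., Special
Volume, Part I, 32--56 (2000)

\bibitem{BSTU} K. Busch, G. Schneider, L. Tkeshelashvili, and H. Uecker, ``Justification of the
nonlinear Schr\"odinger equation in spatially periodic media'', Z. Angew. Math. Phys. {\bf 57},
905--939 (2006)

\bibitem{Cazenave} T. Cazenave, {\em Semilinear Schr\"odinger Equations}, Courant Lecture Notes
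{\bf 10} (AMS, Providence, 2003)

\bibitem{Chen} X. Chen, ``Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation
on the square torus'', arXiv:2611.24906 (2026)

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, ``Transfer of energy
to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation'', Invent. Math.
{\bf 181}, 39--113 (2010)

\bibitem{CV} S. Cuccagna and N. Visciglia, ``Scattering for small energy solutions of NLS with
periodic potential in 1D'', arXiv:0808.3454 (2008)

\bibitem{Dodson} B. Dodson, ``Global well-posedness and scattering for the defocusing,
$L^2$-critical, nonlinear Schr\"odinger equation when $d=2$'', Duke Math. J. {\bf 165}, 3435--3516
(2016)

\bibitem{DPS} T. Dohnal, D. Pelinovsky, and G. Schneider, ``Coupled-mode equations and gap solitons
in a two-dimensional nonlinear elliptic problem with a separable periodic potential'', J. Nonlinear
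Sci. {\bf 19}, 95--131 (2009)

\bibitem{DR} T. Dohnal and D. Rudolf, ``NLS approximation for wavepackets in periodic cubically
nonlinear wave problems in $\R^d$'', arXiv:1710.07077 (2017)

\bibitem{DU} T. Dohnal and H. Uecker, ``Coupled mode equations and gap solitons for the 2D
Gross--Pitaevskii equation with a non-separable periodic potential'', Physica D {\bf 238}, 860--879
(2009)

\bibitem{DW} T. Dohnal and L. Wahlers, ``Coupled mode equations and gap solitons in higher
dimensions'', J. Diff. Eqs. {\bf 269}, 2386--2418 (2020)

\bibitem{FKT} J. Feldman, H. Kn\"orrer, and E. Trubowitz, ``The perturbatively stable spectrum of a
periodic Schr\"odinger operator'', Invent. Math. {\bf 100}, 259--300 (1990)

\bibitem{FV} A. Figotin and I. Vitebskiy, ``Slow light in photonic crystals'', Waves Random Complex
Media {\bf 16}, 293--382 (2006)

\bibitem{GG} P. G\'erard and S. Grellier, {\em The Cubic Szeg\H{o} Equation and Hankel Operators},
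Ast\'erisque {\bf 389} (2017)

\bibitem{GMS} J. Giannoulis, A. Mielke, and C. Sparber, ``Interaction of modulated pulses in the
nonlinear Schr\"odinger equation with periodic potential'', J. Diff. Eqs. {\bf 245}, 939--963 (2008)

\bibitem{GV} J. Ginibre and G. Velo, ``Scattering theory in the energy space for a class of
nonlinear Schr\"odinger equations'', J. Math. Pures Appl. {\bf 64}, 363--401 (1985)

\bibitem{Hani} Z. Hani, ``Long-time instability and unbounded Sobolev orbits for some periodic
nonlinear Schr\"odinger equations'', Arch. Ration. Mech. Anal. {\bf 211}, 929--964 (2014)

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, and N. Visciglia, ``Modified scattering for the
cubic Schr\"odinger equation on product spaces and applications'', Forum Math. Pi {\bf 3}, e4 (2015)

\bibitem{IW} B. Ilan and M.I. Weinstein, ``Band-edge solitons, nonlinear
Schr\"odinger/Gross--Pitaevskii equations, and effective media'', Multiscale Model. Simul. {\bf 8},
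1055--1101 (2010)

\bibitem{Pankov} A. Pankov, ``Periodic nonlinear Schr\"odinger equation with application to photonic
crystals'', Milan J. Math. {\bf 73}, 259--287 (2005)

\end{thebibliography}
\end{document}
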